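\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Stable Minimal Hypersurfaces and Positive Ricci Curvature]{Stable Minimal Hypersurfaces in 4-Manifolds of Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which simply connected 3-manifolds occur as complete two-sided stable minimal hypersurfaces in closed 4-manifolds of positive Ricci curvature. There is exactly one, the complement of a tame Cantor set in $\Sph^3$, and it already occurs for an open set of Ricci-positive metrics on $\Sph^4$.

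Uniqueness comes from the $\mu$-bubble method of Chodosh-Li-Stryker and Wu. The metric on $\Sph^4$ is built from the Kerr instanton and the 5-twist-spun trefoil.
\end{abstract}

\maketitle

\section{Introduction}

A minimal immersion $M^n\to X^{n+1}$ with a global unit normal $\nu$ is stable when every compactly supported Lipschitz function $\phi$ on $M$ satisfies
\begin{equation}\label{stab}
Q(\phi):=\int_M|\nabla\phi|^2-q\phi^2\geq0,\qquad q:=|\sff|^2+\Ric(\nu,\nu).
\end{equation}
If $\Ric>0$, the function $\phi=1$ excludes closed examples. For $n=2$, Schoen-Yau \cite{SY82} excluded complete noncompact ones as well.

For $n=3$, Chodosh-Li-Stryker \cite{CLS24} proved that $q\equiv0$ if $X$ has nonnegative sectional curvature, uniformly positive scalar curvature and weakly bounded geometry. Wu \cite{Wu23} treated the free boundary case. Hong-Wang \cite{HW26a,HW26b} removed the bounded geometry assumption and reached $n=4$; see also \cite{CMR24}. In particular, no positively curved metric on $\Sph^4$ admits a complete two-sided stable minimal immersion.

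Less is known under a Ricci bound alone. Chodosh-Li-Stryker gave an example with $\Ric>0$ near the hypersurface, and showed that an example in a closed Ricci-positive 4-manifold must have infinite topology. The construction of Maximo-Reiser-Semola \cite{MRS25} gives such examples, as noted in \cite{HW26a}. These are totally geodesic, and they use the handles of a hypersurface in a connected sum with copies of $\Sph^2\times\Sph^2$. Two questions remain: what can the hypersurface be, and does the Schoen-Yau theorem survive on the sphere, where this ambient topology is absent? We answer the second question, and we answer the first up to coverings.

\begin{theorem}\label{main}
There is a nonempty open set of smooth metrics on $\Sph^4$ with $\Ric>0$, each of which admits
\begin{itemize}
\item a complete two-sided stable minimal immersion of a 3-manifold;
\item a sequence of closed connected two-sided minimal immersions of Morse index one, whose volumes and first Betti numbers tend to infinity.
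\end{itemize}
\end{theorem}

All of these immersions are coverings of one embedded hypersurface.

\begin{theorem}\label{structure}
Let $X^4$ be closed with $\Ric>0$, and let $M^3\to X$ be a complete two-sided stable minimal immersion. Then the universal cover of $M$ is quasi-isometric to the trivalent tree, and is diffeomorphic to the complement of a tame Cantor set in $\Sph^3$.
\end{theorem}

\begin{corollary}
A simply connected 3-manifold is a complete two-sided stable minimal hypersurface in some closed Ricci-positive 4-manifold if and only if it is the complement of a tame Cantor set in $\Sph^3$. The ambient manifold can be taken to be $\Sph^4$.
\end{corollary}

Two points need a new argument.

The first is the branching of $M$. The key step in \cite{CLS24,Wu23} turns a diameter bound for $\mu$-bubbles into a volume bound for the pieces between them. It is applied along the single nonparabolic end that their curvature assumption allows. We apply it along all ends at once, which turns $M$ into a tree of uniformly bounded pieces, and we read off the shape of the tree from \eqref{stab}. The same decomposition bears on a question in \cite[\S1.2]{CLS24}: whether the results of Li-Wang \cite{LW04} on \emph{proper} immersions extend to nonnegative Ricci curvature.

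\begin{theorem}\label{proper}
Let $X^4$ be complete with bounded geometry, $\Ric\geq0$ and $R\geq2$. Suppose that every pointed limit of $X$ at infinity splits off a line; by \cite{Zhu25} this holds if $X$ has linear volume growth. Then every proper two-sided stable minimal immersion $M^3\to X$ is totally geodesic, and $\Ric(\nu,\nu)=0$ along $M$.
\end{theorem}

We have not been able to remove the splitting hypothesis from this theorem.

The second point is how to produce the tree inside $\Sph^4$. Handles are not available for a totally geodesic hypersurface. Both of its sides have finite fundamental group by Myers' theorem, so it is a rational homology sphere. We use instead the connected sum of two Poincar\'e spheres, which sits in $\Sph^4$ as two pages of an open book whose monodromy has order five. The usual Ricci-positive surgery of Sha-Yang \cite{ShY91} does not close up such a twist. We replace it by the Kerr instanton, which does. The resulting hypersurface is not totally geodesic. Its second fundamental form is concentrated on the neck, and we must show by an explicit estimate that the branching of the universal cover outweighs it.

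Section \ref{setup} contains the preliminaries and an outline.

\section{Set Up}\label{setup}

Hypersurfaces are connected and have no boundary, and $R$ denotes scalar curvature. By \cite{FCS80}, a noncompact $M$ is stable if and only if there is $u>0$ with $\Delta u+qu=0$. Hence stability passes to covers and to smooth pointed limits. The Gauss equation gives
\begin{equation}\label{gauss}
\tfrac12R_M+q=\tfrac12\left(R_X+|\sff|^2\right).
\end{equation}

We say that $X$ has \emph{bounded geometry} if its injectivity radius is positive and its curvature tensor is bounded together with each covariant derivative. The next lemma follows from the curvature estimate in \cite{CLS24}, which rests on \cite{CL24}; compare \cite[Lemmas 3.1 and 3.3]{Wu23}.

\begin{lemma}\label{bg}
Let $X^4$ have bounded geometry and let $M^3\to X$ be a complete two-sided stable minimal immersion. Then $\sff$ and its derivatives are bounded, and $M$ has bounded geometry. In particular there are $v>0$ and $C(\rho)<\infty$ with $\Vol B_{1/2}(x)\geq v$ and $\Vol B_\rho(x)\leq C(\rho)$ for all $x\in M$.
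\end{lemma}

If $R_X\geq2$, then \eqref{gauss} gives $\Delta u\leq(\frac12R_M-1)u$. We use the $\mu$-bubble lemma in the form proved in \cite{CL23}; the free boundary version is \cite[Theorem 6.4]{Wu23}.

\begin{lemma}\label{bubble}
Let $M^3$ be complete, noncompact and orientable, and suppose $\Delta u\leq(\frac12R_M-1)u$ for some $u>0$. Every compact connected smooth domain $K$ lies in the interior of a compact connected smooth domain $\Omega\subset B_{6\pi}(K)$ whose boundary components are 2-spheres of diameter at most $2\pi$.
\end{lemma}

Theorems \ref{structure} and \ref{proper} are proved in Section \ref{tree}. Section \ref{kerr} contains the estimates on the Kerr instanton, and Section \ref{sphere} builds the metric on $\Sph^4$. Stability is proved in Section \ref{proof}. A deformation lemma is left to the Appendix.

\section{$\mu$-bubbles and the Tree Decomposition}\label{tree}

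\begin{proposition}\label{decomp}
Let $R_X\geq2$, and let $M^3\to X^4$ be a complete, noncompact, simply connected, two-sided stable minimal immersion. There is a locally finite family of disjoint 2-spheres of diameter at most $2\pi$ that cuts $M$ into compact pieces of diameter at most $D_0=42\pi$. The dual graph $T$ is a tree. If $x,y$ are interior points of pieces at distance $d_T$ in $T$, then
\begin{equation}\label{qi}
d_T-2\leq d_M(x,y)\leq D_0(d_T+1).
\end{equation}
\end{proposition}

\begin{proof}
Fix $o\in M$ and let $L=10\pi$. For $k\geq1$, Lemma \ref{bubble} gives a connected domain with $B_{kL}(o)\subset\Omega_k\subset B_{(k+1)L-1}(o)$. Call the components of $\p\Omega_k$ the spheres of level $k$, and cut $M$ along all of them. The piece $\Omega_1$ is the root. Every other piece lies in $\Omega_{k+1}\setminus\Omega_k^\circ$ for some $k$, so it is compact. Each sphere separates $M$, so $T$ is a tree.

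Let $x$ lie in a piece $P\subset\Omega_{k+1}\setminus\Omega_k^\circ$, and let $\Sigma$ be the boundary sphere of $P$ facing the root. A minimizing geodesic from $o$ to $x$ has length at most $(k+2)L$, and it crosses $\Sigma$ at distance at least $kL$ from $o$. Thus $d(x,\Sigma)\leq2L$, and $P$ has diameter at most $4L+2\pi$. The root has diameter at most $4L$. This gives the upper bound in \eqref{qi}.

Since each $\Omega_k$ is connected, levels increase strictly as one moves away from the root in $T$. Spheres of different levels are at least $1$ apart. A path from $x$ to $y$ crosses $d_T$ spheres in order, and at most one consecutive pair of them has equal levels. This gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We may assume that $M$ is simply connected and that $R_X\geq2$. Since $\Ric\geq c>0$, the hypersurface $M$ is noncompact and Proposition \ref{decomp} applies.

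We first claim that a compact connected union $U$ of pieces with at most two boundary spheres has uniformly bounded diameter. Use the function $\min\{1,d(\cdot,\p U)\}$ on $U$, extended by zero, in \eqref{stab}. This gives
\[
c\Vol\big(U\setminus B_1(\p U)\big)\leq\Vol B_1(\p U)\leq2C(2\pi+1).
\]
So the 1-neighborhood of $U$ has bounded volume, and the lower volume bound in Lemma \ref{bg} proves the claim.

Discard every sphere whose side away from $o$ is compact. By the claim, the new pieces still have bounded diameter. The new tree has no leaf except possibly the root. If the root is a leaf, merge it with its neighbor and repeat; the claim and \eqref{qi} show that this stops after finitely many steps. For the same reason, chains of vertices of valence two have bounded length. Merge each maximal chain into an adjacent vertex. We obtain a tree $T'$ quasi-isometric to $M$, in which every vertex has valence at least three.

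The valence of $T'$ is also bounded. Both sides of each remaining sphere are noncompact. So beyond each boundary sphere of a piece there is a point at distance exactly $1$ from that sphere. The balls of radius $1/2$ around these points are disjoint and lie in a ball of fixed radius, so Lemma \ref{bg} bounds their number.

Each piece is simply connected by van Kampen's theorem, so by the Poincar\'e conjecture it is $\Sph^3$ with finitely many balls removed. Cut it further into a bounded number of copies of $\Sph^3$ minus three balls. The dual graph is now the trivalent tree, and it is quasi-isometric to $T'$. By Smale's theorem on $\mathrm{Diff}(\Sph^2)$, the oriented gluings are unique up to isotopy. The result of these gluings is the complement of a tame Cantor set.
\end{proof}

For Theorem \ref{proper} we use the spectral splitting theorem of \cite{APX24,CMMR24} in the following case. Suppose a complete 3-manifold has at least two ends and carries $u>0$ with $(\Delta u)g\leq u\Ric$. Then it is isometric to $\Sigma\times\R$ with $\Sigma$ compact.

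\begin{proof}[Proof of Theorem \ref{proper}]
We may assume $M$ is noncompact. Fix $o\in M$. We claim there is $s_0$ such that, for every ray $\gamma$ of $M$ from $o$ and every $s\geq s_0$, the ball $\overline B_8(\gamma(s))$ lies within distance $7$ of $\gamma$.

Suppose this fails for rays $\gamma_j$ and times $s_j\to\infty$. By properness, the images of $\gamma_j(s_j)$ diverge in $X$. By Lemma \ref{bg}, a subsequence converges smoothly to a complete two-sided stable minimal immersion $M_\infty\to Z^3\times\R$ with $\Ric_Z\geq0$. The rays converge to a line $\ell\subset M_\infty$.

Since $Z$ has dimension three and $\Ric_Z\geq0$, every sectional curvature $K$ of $Z\times\R$ is at most $\frac12R$. Let $e$ be a unit vector tangent to $M_\infty$, and let $\Pi$ be the plane orthogonal to $e$ and $\nu$. The Gauss equation gives
\[
\Ric_{M_\infty}(e,e)+q\geq\Ric(e,e)+\Ric(\nu,\nu)-K(e,\nu)=\tfrac12R-K(\Pi)\geq0.
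\]
So a positive Jacobi function satisfies the hypothesis of the splitting theorem.

Apply Proposition \ref{decomp} to the universal cover of $M_\infty$, and lift $\ell$ to it. A line cannot meet one of the spheres at two times more than $2\pi$ apart. Hence the two halves of the lift determine different ends, separated by one of the spheres. The cover is therefore $\Sigma\times\R$. The separating sphere projects onto $\Sigma$, so $\Sigma$ has diameter at most $2\pi$. Every point of $M_\infty$ is then within $2\pi<7$ of $\ell$. This contradiction proves the claim.

Let $K_0=\overline B_{s_0+8}(o)$. By the claim, $\{x\notin K_0:d(x,\gamma)<8\}$ is both open and closed in $M\setminus K_0$. The set $M\setminus K_0$ has finitely many unbounded components, and the union of its bounded components is bounded. Each unbounded component contains the tail of a ray from $o$. So $M$ is covered by a compact set and the 8-neighborhoods of finitely many rays, and Lemma \ref{bg} gives $\Vol B_\rho(o)\leq C\rho$ for $\rho\geq1$. Linear cutoff functions in \eqref{stab} now give $q\equiv0$.
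\end{proof}

\section{The Kerr Neck}\label{kerr}

Let $m>0$ be small and let $a=m/\sqrt{24}$, so that $\sqrt{m^2+a^2}=5a$. Put
\[
D=r^2-2mr-a^2,\qquad S=r^2-a^2\cos^2\vartheta,\qquad B=(r^2-a^2)^2+a^2D\sin^2\vartheta.
\]
The roots of $D$ are $r_+=m+5a>2m$ and $m-5a<0$. For $r>r_+$, the Kerr metric is
\begin{align}
g_K&=S\Big(\frac{dr^2}{D}+d\vartheta^2\Big)+\frac DS(dt-a\sin^2\vartheta\,d\varphi)^2+\frac{\sin^2\vartheta}{S}\big(a\,dt+(r^2-a^2)d\varphi\big)^2\label{kerr1}\\
&=S\Big(\frac{dr^2}{D}+d\vartheta^2\Big)+\frac{DS}{B}dt^2+\frac{B\sin^2\vartheta}{S}(d\varphi+\omega\,dt)^2,\qquad\omega=\frac{2mar}{B}.\label{kerr2}
\end{align}
It is Ricci-flat. It extends smoothly to $\R^2\times\Sph^2$ if $(t,\varphi)$ is identified with $(t+\beta,\varphi-2\pi a/\sqrt{m^2+a^2})$, where $\beta=4\pi mr_+/\sqrt{m^2+a^2}$; see \cite{GH79}. For our choice of $a$ the identification is
\begin{equation}\label{twist}
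(t,\varphi)\sim(t+\beta,\varphi-2\pi/5).
\end{equation}
The polar angle of $\R^2$ is $2\pi t/\beta$, and $\{r=r_+\}$ is the sphere $\{0\}\times\Sph^2$. So the slices $t=0$ and $t=\beta/2$ form one smooth hypersurface. Its two halves are glued along $\{r=r_+\}$ by a rotation in $\varphi$.

We write $g_S$ for the Schwarzschild metric, obtained by setting $a=0$ in \eqref{kerr1}. For $r\geq r_+$ we have $a^2\leq r^2/96$, and hence
\begin{equation}\label{crude}
\tfrac{95}{96}r^2\leq S\leq r^2,\qquad\left(\tfrac{95}{96}\right)^2r^4\leq B\leq r^4,\qquad r(r-r_+)\leq D\leq S.
\end{equation}
Let $f=-\log(1+r^2/4)$. Then $e^{2f}(dr^2+r^2g_{\Sph^2})$ is the unit round metric of $\Sph^3$.

\begin{lemma}\label{kerrricci}
On $\{r\leq1/10\}$, the metric $e^{2f}g_K$ satisfies $\frac13\leq\Ric\leq C$, with $C$ independent of $m$. The same holds for $e^{2f}g_S$.
\end{lemma}

\begin{proof}
Let $e^1,e^2,e^0,e^3$ be the orthonormal coframe given by the four squares in \eqref{kerr1}, in that order. Computing $\Hess r=\frac12\mathcal L_{\nabla r}g_K$ with $\nabla r=(D/S)\p_r$, we find that the only nonzero components are
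\begin{gather*}
r_{11}=r_{00}=\tfrac12\p_r(D/S)=\frac{mr^2+a^2(r\sin^2\vartheta+m\cos^2\vartheta)}{S^2},\qquad r_{22}=r_{33}=\frac{rD}{S^2},\\
r_{12}=-\frac{a^2\sqrt D\sin\vartheta\cos\vartheta}{S^2},\qquad r_{03}=-\frac{ar\sqrt D\sin\vartheta}{S^2}.
\end{gather*}
The diagonal entries are nonnegative, and their sum is $\Delta r=2(r-m)/S\geq r/S\geq1/r$. The off-diagonal entries have size at most $ar^2/S^2\leq(ar/S)\Delta r\leq\frac19\Delta r$. The matrix consists of two $2\times2$ blocks, so
\[
2\Hess r+(\Delta r)g_K\geq\frac{7}{9r}g_K,\qquad|\Hess r|\leq\frac Cr.
\]
Since $g_K$ is Ricci-flat and $f',f''<0$, the conformal change formula gives
\[
\Ric=|f'|\big(2\Hess r+(\Delta r)g_K\big)+|f''|\big(2dr^2+|dr|^2g_K\big)+2f'^2\big(dr^2-|dr|^2g_K\big).
\]
Here $|dr|\leq1$ and $|f'|=\frac r2(1+r^2/4)^{-1}$. So $\Ric$ is bounded, and
\[
\Ric\geq\Big(\frac{7}{18(1+r^2/4)}-\frac{r^2}{2}\Big)g_K\geq\frac13e^{2f}g_K.
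\]
The computation is the same for $a=0$.
\end{proof}

\begin{lemma}\label{kerrslice}
The slices $\{t=\mathrm{const}\}$ are minimal for $e^{2f}g_K$. On $\{r\leq1/100\}$ they satisfy $|\sff|^2\leq0.053\,r_+^4r^{-6}$.
\end{lemma}

\begin{proof}
The isometry $(t,\varphi)\mapsto(2t_0-t,2\varphi_0-\varphi)$ preserves the slice $t=t_0$, fixes its points with $\varphi=\varphi_0$, and reverses the normal. As $\varphi_0$ is arbitrary, the slice is minimal.

For $g_K$, the form \eqref{kerr2} gives
\[
|\sff|^2=\frac12\,\frac{B\sin^2\vartheta}{S}\,\frac{B}{DS}\,|d\omega|^2=\frac{B^2\sin^2\vartheta}{2S^3}\Big(\omega_r^2+\frac{\omega_\vartheta^2}{D}\Big).
\]
We have $B\leq rB_r\leq4r^4$ and $|B_\vartheta|\leq a^2D$. By \eqref{crude},
\[
|\omega_r|\leq2ma\,\frac{3.03\,r^4}{B^2},\qquad\frac{|\omega_\vartheta|}{\sqrt D}\leq2ma\,\frac{r^4}{96B^2}.
\]
Therefore $|\sff|^2\leq18.37\,m^2a^2r^8/(S^3B^2)\leq19.8\,m^2a^2r^{-6}$. The normal derivative of $f$ vanishes, so the conformal change multiplies $|\sff|^2$ by $e^{-2f}\leq1.0001$. Finally, $20m^2a^2=\frac56m^4\leq\frac5{96}r_+^4$.
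\end{proof}

\section{A Ricci-Positive Metric on $\Sph^4$}\label{sphere}

Let $P=\{z_1^2+z_2^3+z_3^5=0\}\cap\Sph^5$ be the Poincar\'e sphere, and let $\iota(z_1,z_2,z_3)=(z_1,z_2,e^{2\pi i/5}z_3)$. The map $\iota$ generates the deck group of the 5-fold cyclic cover $P\to\Sph^3$ branched over the trefoil. It belongs to the Seifert circle action on $P$, so it is an isometry of a metric of constant curvature one \cite{Mil75}. Also $|\pi_1(P)|=120$.

Choose a fixed point $p$ of $\iota$. Near $p$, write the metric as $e^{2f}(dr^2+r^2g_{\Sph^2})$, with coordinates in which $\iota$ is $\varphi\mapsto\varphi-2\pi/5$. Set
\[
\delta=1/100,\qquad\sigma=m^{2/5}.
\]
Constants $C$ in this section do not depend on $m$.

\begin{proposition}\label{metric}
For all small $m$ and every $\epsilon\in(0,1)$, there is a metric on $\Sph^4$ with $\Ric>0$ that contains a closed embedded two-sided minimal hypersurface $N$. It is the union of two isometric copies of $Y=P\setminus\{r<r_+\}$, glued along $\{r=r_+\}$ by a rotation, and it has the following properties.
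\begin{enumerate}
\item The metric of $Y$ does not depend on $\epsilon$. On $\{r\leq\sigma\}$ it is that of a slice of $e^{2f}g_K$. On $\{\sigma\leq r\leq\delta\}$ it agrees with the round metric up to a factor $1+o(1)$ as $m\to0$. On the rest of $Y$ it converges smoothly to the round metric.
\item On $\{r\leq4\sigma\}$ we have $q\leq0.053\,r_+^4r^{-6}+C$. Elsewhere $q=\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a smooth function $0\leq\chi\leq1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\emph{Step 1: removing the rotation.} On the Kerr manifold, for $r\leq\delta$, let
\[
g_1=e^{2f}\big(\chi(r/\sigma)g_K+(1-\chi(r/\sigma))g_S\big).
\]
In the Cartesian coordinates associated with $(r,\vartheta,\varphi,t)$, the $k$-th derivatives of $g_K-g_S$ are $O(m^2r^{-2-k})$. On $\{\sigma\leq r\leq2\sigma\}$, the Ricci tensors of $g_1$ and $e^{2f}g_S$ therefore differ by $O(m^2\sigma^{-4})=O(m^{2/5})$. By Lemma \ref{kerrricci}, $0<\Ric_{g_1}\leq C$ for small $m$.

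The reflections used in Lemma \ref{kerrslice} preserve $g_1$, so the slices remain minimal. They have $|\sff|\leq Cm^2\sigma^{-3}\leq C$ on $\{\sigma\leq r\leq2\sigma\}$. For $r\geq2\sigma$ we have $g_1=h+w_1^2dt^2$, where
\[
h=e^{2f}\Big(\frac{dr^2}{1-2m/r}+r^2g_{\Sph^2}\Big),\qquad w_1=e^f\sqrt{1-2m/r}.
\]

\emph{Step 2: the base.} Extend $h$ to $P\setminus\{r<2\sigma\}$ by replacing $m$ with $m\chi(r/\delta)$, so that $h$ is round outside $\{r\leq2\delta\}$. The metric $e^{-2f}h$ has Ricci eigenvalues $mr^{-3}(-2,1,1)$ for $r\leq\delta$. The conformal terms differ from those of the case $m=0$ by $O(m/r)$. Hence
\[
R_h=6+O(m/r),\qquad\Ric_h\geq2-2e^{-2f}mr^{-3}-O(m/r)\qquad\text{for }2\sigma\leq r\leq\delta,
\]
while $\Ric_h=2h+O(m)$ elsewhere.

Let $r_1=(4m/3)^{1/3}$ and $r_2=(2m)^{1/3}$. For small $m$ we have $4\sigma<r_1<r_2<\delta$. Moreover $R_h>0$ everywhere, and $\Ric_h>0$ on $Y_1=P\setminus\{r<r_1\}$. The function $w_1$ is strictly increasing on $[r_1,r_2]$, because there
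\[
(\log w_1)'>\frac m{r^2}-\frac r2\geq0.
\]

\emph{Step 3: the warping function.} A metric $h+w^2dt^2$ has positive Ricci curvature exactly when
\begin{equation}\label{static}
\Delta w<0\qquad\text{and}\qquad\Hess w<w\Ric_h.
\end{equation}
By Step 1, $w_1$ satisfies \eqref{static} for $2\sigma\leq r\leq r_2$. Solve $\Delta\psi=-1$ on $Y_1$ with $\psi=0$ on $\p Y_1$. By uniqueness, $\psi$ is $\iota$-invariant. Choose $b$ with $w_1(r_1)<b<w_1(r_2)$. For small $\lambda>0$, the function $w_2=b(1+\lambda\psi)$ satisfies \eqref{static} on $Y_1$. It also satisfies $w_1<w_2$ on $\{r=r_1\}$ and $w_1>w_2$ on $\{r=r_2\}$.

Let $\kappa$ be smooth, concave and nondecreasing, with $\kappa(s)=s$ for $s\leq1-\eta$ and $\kappa(s)=1$ for $s\geq1+\eta$. The function $\mu(x,y)=y\kappa(x/y)$ is concave, 1-homogeneous and nondecreasing in each variable. So $w=\mu(w_1,w_2)$ satisfies
\[
\Hess w\leq\mu_x\Hess w_1+\mu_y\Hess w_2,\qquad w=\mu_xw_1+\mu_yw_2,
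\]
and \eqref{static} holds for $w$ on $\{r_1\leq r\leq r_2\}$. If $\eta$ is small, then $w=w_1$ near $r=r_1$ and $w=w_2$ near $r=r_2$. Extend $w$ by $w_1$ on the inside and by $w_2$ on the outside.

\emph{Step 4: the closed manifold.} The metric $h+w^2dt^2$ descends to the mapping torus
\[
\big((P\setminus\{r<2\sigma\})\times\R\big)\big/\,(y,t)\sim(\iota y,t+\beta).
\]
Near the boundary this identification is \eqref{twist} and the metric is $g_1$. Attaching the region $\{r\leq2\sigma\}\cong D^2\times\Sph^2$ of Step 1 gives a closed manifold $X$ with $\Ric>0$.

By Zeeman's fibration theorem \cite{Zee65}, this mapping torus is the exterior of the 5-twist-spun trefoil in $\Sph^4$. Filling a 2-knot exterior with $D^2\times\Sph^2$ gives either $\Sph^4$ or the Gluck twist along the knot \cite{Glu62}. Gordon \cite{Gor76} proved that the Gluck twist along a twist-spun knot is again $\Sph^4$. So $X$ is diffeomorphic to $\Sph^4$.

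\emph{Step 5: the hypersurface.} Let $N$ be the union of the slices $t=0$ and $t=\beta/2$ with the sphere $\{r=r_+\}$. It is smooth, embedded, separating and minimal, and it satisfies (1). Outside $\{r\leq2\sigma\}$ it is totally geodesic with positive scalar curvature.

Apply Lemma \ref{deform} with a cutoff that vanishes on $\{r\leq3\sigma\}$ and equals $1$ outside $\{r<4\sigma\}$. The induced metric and $\sff$ are unchanged. Afterwards $\Ric(\nu,\nu)\leq C$ on $\{r\leq4\sigma\}$, and $\Ric(\nu,\nu)=\epsilon$ elsewhere on $N$. Together with Lemma \ref{kerrslice} and Step 1, this gives (2).
\end{proof}

\section{Proof of Main Theorem}\label{proof}

The universal cover $\widehat Y$ of $Y$ is $\Sph^3$ with 120 balls removed. Let $G$ be a connected 120-regular bipartite graph. Take a copy of $\widehat Y$ for each vertex, and let the two classes of vertices cover the two halves of $N$. Assign the edges at each vertex bijectively to the boundary spheres of its copy. Glue along each edge by lifting the gluing map of $N$. This defines a cover $N_G\to N$.

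We use two kinds of graphs. The first is the 120-regular tree, for which $N_G$ is the universal cover. The second is the infinite family of finite bipartite Ramanujan graphs of degree 120 given by \cite{MSS15}. In both cases
\begin{equation}\label{graph}
\sum_{\text{edges }uv}(\alpha_u-\alpha_v)^2\geq(120-2\sqrt{119})\sum_v\alpha_v^2\geq98\sum_v\alpha_v^2.
\end{equation}
This holds for finitely supported $\alpha$ on the tree, and for $\alpha$ with $\sum_v\alpha_v=0$ on the finite graphs.

Let $Z_v$ be the part of the copy at $v$ that lies outside the necks $\{r<\delta\}$. For a function $\phi$ on $N_G$, let $\alpha_v$ be its mean over $Z_v$. We call a smooth $\phi$ \emph{admissible} if it has compact support and, when $G$ is finite, $\sum_v\alpha_v=0$.

\begin{proposition}\label{gap}
For suitable $m$ and $\epsilon$ there is $c>0$ such that $Q(\phi)\geq c\int_{N_G}\phi^2$ for all graphs $G$ as above and all admissible $\phi$.
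\end{proposition}

\begin{proof}
Put $Q_0(\phi)=Q(\phi)+\epsilon\int\phi^2$. We estimate its part on one half-neck $\{r_+\leq r\leq\delta\}$, on the side of a vertex $u$. Let $d\xi$ be the round area form of $\Sph^2$, and let $F=1-r_+/r$. For small $m$,
\begin{equation}\label{weights}
|\nabla\phi|^2\,d\mathrm{vol}\geq0.98\,r^2\sqrt F\,\phi_r^2\,dr\,d\xi,\qquad d\mathrm{vol}\leq1.01\,\frac{r^2}{\sqrt F}\,dr\,d\xi.
\end{equation}
Indeed, for $r\leq\sigma$ the exact weights are $e^f\sqrt{DB/S}$ and $e^{3f}\sqrt{SB/D}$, and we use \eqref{crude}. For $r\geq\sigma$ we use Proposition \ref{metric}(1) and $F=1-o(1)$.

The substitution $x=r_+/r$ gives
\[
\int_{r_+}^\infty\frac{dr}{r^2\sqrt F}=\frac2{r_+},\qquad\int_{r_+}^\infty\frac{r_+^4\,dr}{r^4\sqrt F}=\frac{16}{15}r_+.
\]
Fix $\xi\in\Sph^2$, and set $E_u=\int_{r_+}^\delta r^2\sqrt F\phi_r^2\,dr$ and $\phi_u=\phi(\delta,\xi)$. By the first integral and Cauchy-Schwarz,
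\begin{equation}\label{osc}
(\phi(r,\xi)-\phi_u)^2\leq\frac{2E_u}{r_+},\qquad\text{so}\qquad\phi(r,\xi)^2\leq2\phi_u^2+\frac{4E_u}{r_+}.
\end{equation}
By the second integral and Proposition \ref{metric}(2),
\[
\int_{r_+}^\delta(q-\epsilon)_+\,\frac{1.01\,r^2}{\sqrt F}\,dr\leq0.058\,r_++C\sigma^3\leq0.06\,r_+
\]
for small $m$, because $\sigma^3=m^{6/5}$. Thus the half-neck contributes to $Q_0$ at least
\[
\int_{\Sph^2}\big(0.74E_u-0.12\,r_+\phi_u^2\big)\,d\xi.
\]

Now consider the whole neck belonging to an edge $uv$. The gluing map preserves $d\xi$, so we may match the radial lines on its two sides. Applying \eqref{osc} at $r=r_+$ from both sides gives $E_u+E_v\geq\frac{r_+}4(\phi_u-\phi_v)^2$. The neck therefore contributes at least
\[
\int_{\Sph^2}\Big(0.02(E_u+E_v)+r_+\big[0.18(\phi_u-\phi_v)^2-0.12(\phi_u^2+\phi_v^2)\big]\Big)d\xi.
\]
By Young's inequality, the square bracket is at least
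\[
0.178(\alpha_u-\alpha_v)^2-0.122(\alpha_u^2+\alpha_v^2)-C\big((\phi_u-\alpha_u)^2+(\phi_v-\alpha_v)^2\big).
\]
The trace and Poincar\'e inequalities on $Z_u$ give $\int_{\Sph^2}(\phi_u-\alpha_u)^2d\xi\leq C\int_{Z_u}|\nabla\phi|^2$. Here $C$ is independent of $m$, by Proposition \ref{metric}(1).

Sum over all edges and add the contributions of the sets $Z_v$, on which $q=\epsilon$. Note that $0.178\cdot98-0.122\cdot120>2$. By \eqref{graph},
\[
Q_0(\phi)\geq(1-Cr_+)\sum_v\int_{Z_v}|\nabla\phi|^2+8\pi r_+\sum_v\alpha_v^2+0.02\sum_{\text{edges }uv}\int_{\Sph^2}(E_u+E_v)\,d\xi.
\]
Fix $m$ so small that $Cr_+\leq\frac12$. By \eqref{weights}, \eqref{osc} and the trace and Poincar\'e inequalities, the right side is at least $2c\int\phi^2$. The constant $c>0$ depends on $m$, but not on $G$ or $\epsilon$. Choosing $\epsilon<\min\{c,1\}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
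Take the metric $g$ given by Propositions \ref{metric} and \ref{gap}. When $G$ is the tree, $N_G\to\Sph^4$ is a complete two-sided stable minimal immersion.

When $G$ is finite, $Q$ is positive definite on a subspace of codimension one, and $Q(1)<0$. So $N_G$ has index one and nullity zero. If $G$ has $k$ vertices, then $\Vol N_G=60k\Vol N$ and $b_1(N_G)=b_1(G)=59k+1$. Both tend to infinity with $k$.

It remains to perturb $g$. A Jacobi field on $N$ would lift to a finite cover $N_G$, so $N$ has none. By the implicit function theorem, each metric $g'$ close to $g$ has a minimal hypersurface $N'$ that is a small normal graph over $N$. Its induced metric and its potential $q'$ are uniformly close to those of $N$. Since $q$ is bounded, Proposition \ref{gap} improves to
\[
Q(\phi)\geq c'\int_{N_G}|\nabla\phi|^2+\phi^2
\]
for admissible $\phi$, with $c'>0$ independent of $G$. If $g'$ is close enough to $g$, the same inequality holds on all the covers $N'_G$, for the same functions, with constant $c'/2$. Positivity of the Ricci curvature is an open condition, so both conclusions hold for $g'$.
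\end{proof}

\section{Appendix}

The following lemma is a case of Gromov's local flexibility principle \cite{BH22}. The idea of making the normal Ricci curvature small along a totally geodesic hypersurface with positive scalar curvature appears in \cite{CLS24,MRS25}. We need a version localized to part of the hypersurface.

\begin{lemma}\label{deform}
Let $(X^4,g)$ be closed with $\Ric>0$, and let $N$ be a closed embedded two-sided hypersurface. Suppose $\sff=0$ and $R_N>0$ on an open set $U\subset N$. Let $\epsilon>0$ and $\zeta\in C_c^\infty(U)$ with $0\leq\zeta\leq1$. Then there is a metric $\tilde g$ with positive Ricci curvature that agrees with $g$ to first order along $N$ and satisfies
\[
\widetilde{\Ric}(\nu,\nu)=(1-\zeta)\Ric(\nu,\nu)+\zeta\epsilon\qquad\text{on }N.
\]
\end{lemma}

\begin{proof}
For a metric $ds^2+h_s$, with primes denoting derivatives in $s$,
\begin{gather*}
\Ric(\p_s,\p_s)=-\tfrac12\tr h''+\tfrac14|h'|^2,\qquad\Ric(\p_s,\cdot)=\tfrac12(\operatorname{div}h'-d\tr h'),\\
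\Ric|_{TN}=\Ric_{h_s}-\tfrac12h''+\tfrac12h'h^{-1}h'-\tfrac14(\tr h')h'.
\end{gather*}
Over $U$, write $g=ds^2+g_s$ with $g_s=g_0-s^2K+O(s^3)$. At $s=0$ the Ricci tensor of $g$ is
\[
\mathcal R(K):=(\tr K)\,ds^2+(\Ric_N+K),
\]
which is an affine function of $K$. Put $K_1=-\Ric_N+\frac13(R_N+\epsilon)g_0$. Then
\[
\mathcal R(K_1)=\epsilon\,ds^2+\tfrac13(R_N+\epsilon)g_0>0.
\]

Let $\chi$ be as in Section \ref{sphere}. For $\tau$ small and $\Lambda\geq1$, set $\theta(s)=\chi\big(2+\Lambda^{-1}\log(|s|/\tau)\big)$. This function equals $1$ near $s=0$, vanishes for $|s|\geq\tau$, and satisfies $|s\theta'|+|s^2\theta''|\leq C/\Lambda$. Define
\[
\tilde g=ds^2+h_s,\qquad h_s=g_s-s^2\theta(s)\,\zeta\,(K_1-K).
\]
Over the support of $\zeta$ and for $|s|\leq\tau$, we have $h_s=g_0+O(\tau^2)$ in $C^2$ and $h_s'=O(\tau)$ in $C^1$. Also
\[
h_s''=-2\big((1-\theta\zeta)K+\theta\zeta K_1\big)+O(\tau+\Lambda^{-1}).
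\]
The formulas above give
\[
\widetilde{\Ric}=(1-\theta\zeta)\mathcal R(K)+\theta\zeta\,\mathcal R(K_1)+O(\tau+\Lambda^{-1}).
\]
This is positive definite for small $\tau$ and large $\Lambda$. At $s=0$ the error term vanishes, which gives the stated value of $\widetilde{\Ric}(\nu,\nu)$.
\end{proof}

\end{document}
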